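\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Mphi}{\mathbf M_{\Phi}}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=2.2em}

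\title[A strong halfspace theorem for anisotropic minimizers]
{A Strong Halfspace Theorem and a Strict Maximum Principle for
Anisotropic Perimeter Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a strong halfspace theorem for global minimizers of a uniformly
elliptic anisotropic perimeter in every dimension: the boundaries of two
nested minimizers are parallel hyperplanes or approach each other at a
polynomial rate.  The underlying estimate also gives a strict maximum
principle at points where both boundaries are singular.  For even
integrands, nesting is unnecessary, and every global minimizing boundary is
connected and satisfies the Sobolev--Poincar\'e inequality of
Bombieri--Giusti.  For non-even integrands, we show that nesting is necessary
in every ambient dimension at least four, and that in high dimensions a
global minimizing boundary can be disconnected.
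\end{abstract}

\maketitle

\section{Introduction}

Strong halfspace theorems say that two minimal objects cannot stay apart
unless both are flat.  The model is the theorem of Hoffman--Meeks that two
disjoint, connected, properly immersed minimal surfaces in $\R^3$ are
parallel planes \cite{HM90}.  For area-minimizing boundaries of arbitrary
dimension, the relative position of two solutions is governed by two
classical results.  Bombieri--Giusti proved that a global minimizing boundary
is indecomposable and supports Poincar\'e and Harnack inequalities
\cite{BG72}.  Moschen and Simon proved that nested minimizing boundaries which
touch must agree near the contact point, even if that point is singular
\cite{Mos77,Sim87}; see also \cite{Ilm96}.  The classical arguments use the
monotonicity formula and the fact that blow-ups are cones.

For an anisotropic energy $\int\Phi(\nu)\,d\HH^n$ there is no such formula
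\cite{All74}, and minimizers can be singular already in $\R^4$
\cite{Mor91,MY21}.  The maximum principles of Solomon--White \cite{SW89},
De Philippis--Maggi \cite[Lemma~2.13]{DPM15}, and Novack--Resende
\cite[Lemma~4.2]{NR26} require one of the two hypersurfaces to be smooth.
Qian--Wang--Wei treat contact along the singular axis of a cylinder over a
Lawson cone, for particular integrands and under symmetry and monotonicity
assumptions \cite[Proposition~2.6]{QWW26}.

On the global side, Yang recently proved that a minimizer whose nonempty
boundary lies in a halfspace is a halfspace \cite[Theorem~1.4]{Yan26a}.  That
theorem, which follows the work of Du--Mooney--Yang--Zhu on graphs
\cite{DMYZ25}, is our starting point.  Yang also proved that the gradient of
a nonaffine entire anisotropic minimal graph grows at least like a fixed power
of the radius \cite{Yan26b}.

In this paper we replace the halfspace in Yang's theorem by an arbitrary
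minimizer, possibly singular, and we make the conclusion quantitative.  The
method yields anisotropic versions of the theorems of Moschen--Simon and
Bombieri--Giusti.  We also show by examples which conclusions require an even
integrand.  No novelty is claimed for the area integrand.

We use the setting of \cite{Yan26a}.  Let $n\ge2$.  A convex, positively
one-homogeneous function $\Phi$ on $\R^{n+1}$ is an \emph{admissible
integrand} if it is $C^3$ away from the origin and, for some
$\lambda\in(0,1]$,
\begin{equation}\label{eq:integrand}
 \lambda\le\Phi(\nu),\qquad
 \|\Phi\|_{C^3(\mathbb S^n)}\le\lambda^{-1},\qquad
 \lambda|\tau|^2\le D^2\Phi(\nu)[\tau,\tau]\le\lambda^{-1}|\tau|^2
\end{equation}
for all $\nu\in\mathbb S^n$ and $\tau\perp\nu$.  Throughout, $\Phi$ is
admissible.  If $E$ has locally finite perimeter, with reduced boundary
$\partial^*E$ and outer normal $\nu_E$, put
$P_\Phi(E;W):=\int_{W\cap\partial^*E}\Phi(\nu_E)\,d\HH^n$.

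\begin{definition}
We call $E$ a \emph{minimizer} in an open set $U$ if
$P_\Phi(E;W)\le P_\Phi(G;W)$ for all open $W\Subset U$ and all $G$ of locally
finite perimeter with $E\triangle G\Subset W$.  We always choose an open
representative for which
\[
 M_E:=U\cap\partial E=U\cap\supp|D\chi_E|.
\]
The minimizer is \emph{global} if $U=\R^{n+1}$, and \emph{nontrivial} if
$M_E\ne\varnothing$.  The set $\Reg E$ consists of the points of $M_E$ near
which $E$ is a $C^2$ subgraph in suitable coordinates, and
$\Sing E:=M_E\setminus\Reg E$.
\end{definition}

\begin{theorem}[Strong halfspace theorem]\label{thm:halfspace}
There is $\alpha=\alpha(n,\Phi)>0$ with the following property.  Let $E$ and
$F$ be nontrivial global minimizers, and assume that $E\subset F$ or that
$\Phi$ is even.  Then $M_E$ and $M_F$ are parallel hyperplanes, or
\begin{equation}\label{eq:decay}
 \dist(M_E\cap B_R,M_F)=O(R^{-\alpha})\qquad\text{as }R\to\infty.
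\end{equation}
In particular, if $\dist(M_E,M_F)>0$, then $E$ and $F$ are halfspaces.
\end{theorem}

\begin{remark}
When one of the two sets is a halfspace, the last assertion is
\cite[Theorem~1.4]{Yan26a}, which we use in the proof.  When $E$ is the
subgraph of a nonaffine entire solution $u$ and $F=E+e_{n+1}$,
\eqref{eq:decay} gives the gradient growth gap
$\sup_{B_R}|Du|\ge cR^\alpha$ of \cite{Yan26b}.  The form of
\eqref{eq:decay} is optimal.  Indeed, the minimizing leaves of Mooney--Yang
are disjoint from their asymptotic cone and approach it at a rate $R^{-\mu}$,
where $\mu>0$ is arbitrarily small for suitable even integrands on $\R^4$
\cite{MY21,MY24}.  Thus disjointness does not force flatness, and $\alpha$
must depend on $\Phi$.
\end{remark}

The local counterpart of Theorem~\ref{thm:halfspace} assumes no regularity at
the contact point.

\begin{theorem}[Strict maximum principle]\label{thm:smp}
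Let $E\subset F$ be minimizers in $U$, and let $x_0\in M_E\cap M_F$.
\begin{enumerate}
\item The point $x_0$ lies in the closure of a common connected component of
$\Reg E$ and $\Reg F$.
\item If $\Phi$ is even, then $E=F$ in a neighborhood of $x_0$.
\end{enumerate}
\end{theorem}

For even integrands this leads to the inequality on which the theory of
Bombieri--Giusti rests.  We write $\nabla$ for the tangential gradient.

\begin{theorem}[Connectedness and Poincar\'e inequality]\label{thm:poincare}
Let $\Phi$ be even.
\begin{enumerate}
\item If $E$ is a nontrivial global minimizer, then $\Reg E$ is connected.
\item There are $L,C<\infty$, depending only on $n$ and $\Phi$, such that, if
$E$ is a minimizer in $B_{2Lr}(x_0)$, $x_0\in M_E$, and $f$ is Lipschitz, then
\begin{equation}\label{eq:poincare}
 \inf_{a\in\R}\|f-a\|_{L^{n/(n-1)}(M_E\cap B_r(x_0))}
 \le C\int_{M_E\cap B_{2Lr}(x_0)}|\nabla f|\,d\HH^n.
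\end{equation}
\end{enumerate}
\end{theorem}

Yang's theorem holds without evenness, so it is natural to ask whether the
same is true of all three theorems above.  The answer is negative.

\begin{theorem}[Non-even integrands]\label{thm:examples}\leavevmode
\begin{enumerate}
\item For every $n\ge3$ there are a smooth admissible integrand on $\R^{n+1}$
and nontrivial global minimizers $E,F$, neither of them a halfspace, with
$\dist(E,F)>0$.
\item For all sufficiently large $n$ one can arrange that $E\cup F$ is a
global minimizer as well.  For the same integrand there are two nested
minimizing cones which differ in every neighborhood of their common vertex.
\end{enumerate}
\end{theorem}

For $n=2$ all nontrivial global minimizers are halfspaces, by the regularity
theorem of \cite{SSA77} and a blow-down.  Hence the range of dimensions in
(a) is optimal.  Part (b) shows that Theorem~\ref{thm:smp}(b) and both parts
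of Theorem~\ref{thm:poincare} fail without evenness.  We do not determine the
least dimension in which this happens.

The positive results come from a single estimate.  A \emph{nested pair} in
$U$ consists of open sets $E,F\subset\R^{n+1}$ which are minimizers in $U$
and satisfy $E\cap U\subset F\ne\R^{n+1}$.  Put
\[
 d_F(x):=\dist(x,\R^{n+1}\setminus F).
\]
For $x\in M_E$, the \emph{regularity scale} $\rho_E(x)$ is the supremum of
all $r>0$ such that $B_r(x)\subset U$, $M_E\cap B_r(x)\subset\Reg E$, and
\[
 |\nu_E(y)-\nu_E(z)|\le r^{-1}|y-z|\qquad\text{for all }y,z\in M_E\cap B_r(x);
\]
compare \cite{CN13}.  We set $\rho_E=0$ on $\Sing E$.

\begin{proposition}[Transfer of the gap to a regular point]\label{prop:main}
There are $c,C>0$, depending only on $n$ and $\Phi$, with the following
property.  If $(E,F)$ is a nested pair in $U\supset B_{2r}(x_0)$ and
$x_0\in M_E$, then some $x\in M_E\cap B_r(x_0)$ satisfies
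\[
 \rho_E(x)\ge cr,\qquad d_F(x)\le C\,d_F(x_0).
\]
\end{proposition}

The proof has three parts.  First, we slide paraboloids under $d_F$ along
$M_E$.  This is the method of Cabr\'e and Savin \cite{Cab97,Sav07}, applied to
singular varieties in \cite{San18} and to anisotropic graphs in
\cite{DMYZ25}; the contact map has the form used by Brendle \cite{Bre21}.  For
differential inequalities satisfied by the distance between Euclidean minimal
hypersurfaces, see \cite{Ilm96,CM26}.  In our setting the anisotropy produces
an error which can be absorbed only where $d_F$ is positive and nearly
minimal, so this step may operate at a very small scale.  Second, we return
to the scale $r$ along a chain on which $\rho_E$ doubles at each step.  A
weight in the choice of the starting point pays for the accumulated Harnack
constants.  Third, we remove the positivity assumption by approximating $E$
from inside.

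The paper is organized as follows.  Section~\ref{sec:prelim} collects the
facts about a single minimizer and about contact at regular points.
Sections~\ref{sec:measure} and \ref{sec:chains} prove
Proposition~\ref{prop:main} and Theorem~\ref{thm:smp}(a).
Section~\ref{sec:even} treats even integrands, and
Section~\ref{sec:halfspace} proves Theorem~\ref{thm:halfspace}.  The examples
are constructed in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

We begin with the results that we quote, and then draw three consequences.
Up to Section~\ref{sec:examples}, the letters $c$ and $C$ denote positive
constants depending only on $n$ and $\Phi$, unless stated otherwise.

Let $T_E$ be the oriented boundary current of $E$.  For an integer rectifiable
$n$-current $T$ with unit normal $\nu_T$, let
$\Mphi(T;W):=\int_W\Phi(\nu_T)\,d\|T\|$.  This is subadditive in $T$ by
convexity, and $\Mphi(T_E;W)=P_\Phi(E;W)$.

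\begin{proposition}[Density, compactness, and regularity]\label{prop:known}
Let $E$ be a minimizer in $U$.
\begin{enumerate}
\item We have $|D\chi_E|=\HH^n\llcorner M_E$ in $U$.  If $x\in M_E$ and
$B_r(x)\subset U$, then $cr^n\le\HH^n(M_E\cap B_r(x))\le Cr^n$.
\item Let $E_j$ be minimizers in $U_j$, where either $U_j=U$, or
$U=\R^{n+1}$ and every ball lies in $U_j$ for large $j$.  A subsequence
converges in $L^1_{\rm loc}(U)$ to a minimizer.  If $E_j\to E$ in this sense,
then $|D\chi_{E_j}|\stackrel{*}{\rightharpoonup}|D\chi_E|$, and
$M_{E_j}\to M_E$ locally in Hausdorff distance.
\item We have $\HH^{n-2}(\Sing E)=0$, and
\begin{equation}\label{eq:EL}
 \tr\bigl(D^2\Phi(\nu_E)S_E\bigr)=0\quad\text{on }\Reg E,
 \qquad S_E:=\nabla\nu_E.
\end{equation}
If $E_j\to E$ and $x\in\Reg E$, then, in a fixed cylinder about $x$ and for
large $j$, the $E_j$ are subgraphs of functions converging in $C^2$.
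\item If $U$ is convex, then $\Mphi(T_E;W)\le\Mphi(T_E+S;W)$ for every open
$W\Subset U$ and every integral $n$-cycle $S$ compactly supported in $W$.
\end{enumerate}
\end{proposition}

For (a) and (b), see \cite[Lemma~2.8 and Theorem~2.9]{DPM15}.  Part (d) is
\cite[Proposition~5.4]{Yan26a}.  It is stated there for global minimizers,
but its proof modifies $E$ only in the convex hull of $\supp S$.  Part (c) is
the regularity theory of \cite{SSA77} together with Schauder estimates; see
also \cite[Section~2]{Yan26a}.  By (a) and (c), $\Reg E$ is dense in $M_E$.

\begin{theorem}[{Yang \cite[Theorem~1.4]{Yan26a}}]\label{thm:yang}
A nontrivial global minimizer whose boundary is contained in a closed
halfspace is a halfspace.
\end{theorem}

\begin{lemma}[Regular contact]\label{lem:contact}\leavevmode
\begin{enumerate}
\item Let $E$ be a minimizer, let $x\in M_E$, and let $g$ be $C^1$ near $x$
with $Dg(x)\ne0$.  If $g|_{M_E}$ has a local minimum at $x$, then
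$x\in\Reg E$.
\item Let $(E,F)$ be a nested pair, and let $x\in M_E\cap M_F$ be regular for
one of the two sets.  Then $x$ belongs to a common component $N$ of $\Reg E$
and $\Reg F$, and $E=F$ near each point of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the boundary of a blow-up at $x$ contains the origin and lies in
$\{y:y\cdot Dg(x)\ge0\}$.  The blow-up is a halfspace by
Theorem~\ref{thm:yang}, so $x$ is regular by Proposition~\ref{prop:known}(c).

In (b), the other boundary lies locally on one side of a $C^2$ hypersurface
through $x$, so it is regular at $x$ by (a).  Near $x$ the two sets are then
subgraphs of ordered solutions of the same elliptic equation, and they agree
by Hopf's maximum principle.  Thus
$\Reg E\cap M_F=\Reg E\cap\Reg F=M_E\cap\Reg F$ is open and closed in both
$\Reg E$ and $\Reg F$.
\end{proof}

\begin{lemma}[Components]\label{lem:components}
Let $E$ be a minimizer in $U$, where $U$ is a ball or $\R^{n+1}$, and let $N$
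be a component of $\Reg E$.  There is a minimizer $E_N$ in $U$ with
$T_{E_N}=T_E\llcorner N$, and hence $M_{E_N}=U\cap\overline N$.  Moreover,
\begin{equation}\label{eq:component-density}
 \HH^n(N\cap B_r(x))\ge cr^n\qquad\text{if }x\in N\text{ and }B_r(x)\subset U.
\end{equation}
The components form a locally finite family, and none is relatively compact
in $U$.
\end{lemma}

\begin{proof}
The current $T_N:=T_E\llcorner N$ has no boundary in $U\setminus\Sing E$.
Since $\HH^{n-1}(\Sing E)=0$, the upper density bound gives cutoff functions
which vanish near any given compact part of $\Sing E$, tend to one almost
everywhere, and have gradients tending to zero in $L^1(M_E)$.  Hence
$\partial T_N=0$ in $U$.  As $U$ is convex,
$\nu_E\HH^n\llcorner N=-Dv$ for some $v\in BV_{\rm loc}(U)$.

The function $v$ is locally constant off $\overline N$ and jumps by one across
$N$.  Since $N$ is connected, we may add a constant so that $v=\chi_E$ near
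every point of $N$.  Choose $t\in(0,1)$ for which $E_N:=\{v>t\}$ has locally
finite perimeter.  Then $T_{E_N}=T_N$, because
$\HH^n(U\cap\overline N\setminus N)=0$.  If
$G\triangle E_N\Subset W\Subset U$, Proposition~\ref{prop:known}(d) with
$S=T_G-T_N$ gives
\[
 P_\Phi(E_N;W)+\Mphi(T_E-T_N;W)=\Mphi(T_E;W)
 \le P_\Phi(G;W)+\Mphi(T_E-T_N;W).
\]
So $E_N$ is a minimizer.  Its lower density bound is
\eqref{eq:component-density}, which implies local finiteness.  If
$N\Subset U$, then $\varnothing$ or $U$ would be a competitor for $E_N$ with
zero energy.
\end{proof}

The function $\rho_E$ is either $1$-Lipschitz on $M_E$ or identically
infinite, and it does not decrease when $U$ is enlarged.  If it is infinite,
then $\nu_E$ is constant and $E$ is a halfspace.  If $\rho_E(x)\ge r$, then
$|\nu_E-\nu_E(x)|\le1/2$ in $B_{r/2}(x)$.  In the cylinder of radius and
half-height $r/4$ with center $x$ and axis $\nu_E(x)$, the set $E$ is
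therefore the subgraph of a function $u$ with $|Du|\le1$ and $|D^2u|\le C/r$.

\begin{lemma}[The regularity scale]\label{lem:scale}\leavevmode
\begin{enumerate}
\item If $E_j\to E$ and $M_{E_j}\ni x_j\to x\in M_E$, then
$\rho_{E_j}(x_j)\to\rho_E(x)$.
\item Suppose also that $M_{E_j}\ni x_j'\to x'$, and that $x,x'$ lie in one
component of $\Reg E$.  For large $j$, the points $x_j,x_j'$ are joined in
$M_{E_j}$ by paths of uniformly bounded length on which $\rho_{E_j}$ is
uniformly bounded away from zero.
\item For every $\eta>0$ there is $\sigma=\sigma(n,\Phi,\eta)>0$ such that
every minimizer $E$ in $U\supset B_{2r}(x)$ satisfies
$\HH^n(\{\rho_E<\sigma r\}\cap B_r(x))\le\eta r^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), lower semicontinuity follows from $C^2$ convergence on compact
subsets of $\Reg E$.  Conversely, suppose that $\rho_{E_j}(x_j)\ge r$ along a
subsequence.  The graphical description above shows that $E$ is locally a
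$C^{1,1}$ subgraph in $B_r(x)$, and hence regular there.  The Lipschitz bound
for the normals passes to the limit, so $\rho_E(x)\ge r$.

For (b), cover a path from $x$ to $x'$ in $\Reg E$ by finitely many of the
cylinders in Proposition~\ref{prop:known}(c), and use (a).

If (c) fails, then after rescaling there are minimizers $E_j\to E$ in $B_2$
with $\HH^n(\{\rho_{E_j}<1/j\}\cap B_1)>\eta$.  Choose an open set
$O\Subset B_2$ containing $\Sing E\cap\overline{B_1}$ with
$|D\chi_E|(\overline O)<\eta$.  By (a),
$\{\rho_{E_j}<1/j\}\cap B_1\subset O$ for large $j$.  This contradicts the
convergence of the perimeter measures.
\end{proof}

\section{A measure estimate for the gap between nested minimizers}
\label{sec:measure}

In this section, we prove two estimates for $d_F$ on $M_E$.  The first says
that a value which is nearly minimal in a ball is nearly attained on a set of
definite measure.  Singularities do not interfere, because every contact
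point turns out to be regular.  The second is the classical Harnack
inequality below the regularity scale.

\begin{lemma}[Measure estimate]\label{lem:abp}
Let $(E,F)$ be a nested pair in $U\supset B_r(x_0)$, with $x_0\in M_E$.
Suppose that $\delta:=d_F(x_0)>0$ and that $d_F\ge\delta/2$ on
$M_E\cap B_r(x_0)$.  Then
\[
 \HH^n\bigl(M_E\cap B_{r/2}(x_0)\cap\{d_F\le2\delta\}\bigr)\ge cr^n.
\]
\end{lemma}

\begin{proof}
Take $x_0=0$ and $r=1$, and let $\delta_0=\delta_0(n,\Phi)$ be small.  If
$\delta\ge\delta_0$, then $d_F\le2\delta$ in $B_{\delta_0}$, and the density
bound suffices.  Assume that $\delta<\delta_0$.  Set $a:=32\delta$ and
\[
 G_p(x):=d_F(x)+\frac a2|x-p|^2,\qquad p\in\overline{B_{1/8}}.
\]
We have $G_p(0)\le5\delta/4$, and $G_p\ge9\delta/4$ outside $B_{1/2}$.  So
$G_p$ attains its minimum over $M_E\cap B_1$, and every minimum point $x$
lies in $B_{1/2}$ and satisfies
\begin{equation}\label{eq:contact-value}
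 \delta/2\le d\le5\delta/4,\qquad d:=d_F(x).
\end{equation}
Fix such $p$ and $x$.  Let $y\in M_F$ be a nearest point to $x$, and put
$e:=(y-x)/d$.

\emph{Step 1: regularity at the contact point.}
The function
\begin{equation}\label{eq:two-point}
 (x',y')\longmapsto|x'-y'|+\frac a2|x'-p|^2
\end{equation}
has a local minimum on $M_E\times M_F$ at $(x,y)$.  Its partial gradients
$-e+a(x-p)$ and $e$ are nonzero.  By Lemma~\ref{lem:contact}(a),
$x\in\Reg E$ and $y\in\Reg F$.  Since $B_d(x)\subset F$, we have
$\nu_F(y)=e$.  With $\nu:=\nu_E(x)$, the first-order condition reads
\begin{equation}\label{eq:first-order}
 e-a(x-p)=\mu\nu,\qquad \bigl||\mu|-1\bigr|\le a.
\end{equation}
The function $G_p$ decreases strictly along the segment from $x$ to $y$, so
$(x,y]$ misses $M_E$.  As $y\notin E$, this segment lies outside $E$, and
$e\cdot\nu\ge0$.  It follows that $\mu>0$ and
\begin{equation}\label{eq:tilt}
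 |\nu-e|\le2a.
\end{equation}
Moreover, \eqref{eq:first-order} determines the part of $e$ orthogonal to
$\nu$.  Hence it determines $e$, and the nearest point $y$ is unique.

Write $S_F=S_F(y)$.  The Hessian of \eqref{eq:two-point} on $M_E\times M_F$
is nonnegative.  Its $y'y'$ block is $(I-dS_F)/d$, and its mixed block is
$(v,w)\mapsto-v\cdot w/d$ on $\nu^\perp\times e^\perp$.  A null vector
$w\in e^\perp$ of $I-dS_F$ must therefore be parallel to $\nu$, and so $w=0$
by \eqref{eq:tilt}.  Thus $I-dS_F>0$.  Apply the inverse function theorem to
$(y',s)\mapsto y'-s\nu_F(y')$.  Since $y$ is the unique nearest point, we
find that $d_F$ is $C^2$ near $x$, with
\[
 Dd_F(x)=-e,\qquad D^2d_F(x)=-Q.
\]
Here $Qe=0$ and $Q=S_F(I-dS_F)^{-1}$ on $e^\perp$.

\emph{Step 2: the Hessian bound.}
On $e^\perp$ we have $I+dQ>0$ and $Q-S_F=dQ^2(I+dQ)^{-1}$.  Equation
\eqref{eq:EL} for $F$ gives
\[
 \tr\bigl(D^2\Phi(e)Q\bigr)\ge\lambda\frac{d\|Q\|^2}{1+d\|Q\|}.
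\]
The Hessian of $G_p|_{M_E}$ at $x$ is
\[
 P=(aI-Q)|_{\nu^\perp}+\mu S_E(x)\ge0.
\]
Contract it with $D^2\Phi(\nu)$.  By \eqref{eq:EL} for $E$,
\eqref{eq:tilt}, and the $C^3$ bound on $\Phi$,
\begin{equation}\label{eq:trace}
 \lambda\tr P+\lambda\frac{d\|Q\|^2}{1+d\|Q\|}\le Ca(1+\|Q\|).
\end{equation}
By \eqref{eq:contact-value} we have $a\le64d$, so
$\|Q\|^2\le C(1+\|Q\|)(1+d\|Q\|)$.  For small $\delta_0$ this forces
$\|Q\|\le C$.  Returning to \eqref{eq:trace}, we obtain $0\le P\le CaI$.

\emph{Step 3: the area formula.}
Let $\mathcal Z$ be the compact set of all minimum points, as $p$ ranges over
$\overline{B_{1/8}}$.  By Step~1, the map
\[
 \mathcal T(x,t):=x+a^{-1}\nabla d_F(x)+t\nu_E(x)
\]
is $C^1$ near $\mathcal Z\times\R$ in $\Reg E\times\R$.  If $x$ minimizes
$G_p$ and $t=(p-x)\cdot\nu_E(x)$, then $|t|\le1$ and $\mathcal T(x,t)=p$.  At
such a point $\partial_t\mathcal T=\nu_E$, and the tangential part of
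$\partial_x\mathcal T$ is $I+a^{-1}\nabla^2d_F+tS_E=a^{-1}P$.  The Jacobian
there is $\det(a^{-1}P)\le C$.  Hence $|B_{1/8}|\le C\HH^n(\mathcal Z)$, and
the lemma follows from \eqref{eq:contact-value}.
\end{proof}

\begin{lemma}[Harnack inequality along paths]\label{lem:harnack}
Let $(E,F)$ be a nested pair and let $r,\ell>0$.  If $x$ and $x'$ are joined
in $M_E$ by a path of length at most $\ell r$ on which $\rho_E\ge r$, then
$d_F(x')\le C(n,\Phi,\ell)\,d_F(x)$.
\end{lemma}

\begin{proof}
By scaling and subdivision, it is enough to find $j$ such that
$\rho_E(0)\ge1$ implies $d_F\le j\,d_F(0)$ on $M_E\cap B_{1/j}$.  Otherwise
there are nested pairs $(E_j,F_j)$ in $B_1$ with $\rho_{E_j}(0)\ge1$, and
points $x_j\in M_{E_j}\cap B_{1/j}$ with $d_{F_j}(x_j)>j\,d_{F_j}(0)$.  Since
$d_{F_j}$ is $1$-Lipschitz, $d_{F_j}(0)\to0$.

Pass to limits $E\subset F$ in $B_1$.  Then $0\in\Reg E\cap M_F$, so $E=F$
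near the origin by Lemma~\ref{lem:contact}(b).  In a fixed cylinder, $E_j$
and $F_j$ are therefore subgraphs of solutions $u_j\le v_j$ with uniformly
bounded gradients.  The difference $v_j-u_j$ solves a uniformly elliptic
linear equation in divergence form.  In a smaller cylinder it is comparable
to $d_{F_j}$ on the graph of $u_j$.  The Harnack inequality \cite{Mos61}
gives $d_{F_j}(x_j)\le Cd_{F_j}(0)$ with $C$ independent of $j$, a
contradiction.
\end{proof}

\section{Harnack chains and the strict maximum principle}\label{sec:chains}

In this section, we prove Proposition~\ref{prop:main}.  We cannot assume that
the regular set is connected.  It is enough to know that every component is
too large to lie in the region where the regularity scale is small.

\begin{lemma}[Doubling the regularity scale]\label{lem:doubling}
There is $\Lambda=\Lambda(n,\Phi)\ge1$ with the following property.  Let $E$
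be a minimizer in $U$, let $r:=\rho_E(x)\in(0,\infty)$, and suppose that
$B_{2\Lambda r}(x)\subset U$.  Then $x$ is joined to a point $x'$ with
$\rho_E(x')=2r$ by a path in $\{\rho_E\ge r/\Lambda\}$ of length at most
$\Lambda r$.
\end{lemma}

\begin{proof}
Suppose that $E_j$ is a counterexample for $\Lambda=j$, normalized by $x=0$
and $r=1$.  A subsequence converges to a global minimizer $E$ with
$\rho_E(0)=1$.  Let $N$ be the component of $\Reg E$ through the origin.  By
\eqref{eq:component-density} and Lemma~\ref{lem:scale}(c), there is
$\sigma>0$ such that, for every $R$, some point of $N\cap B_R$ has
$\rho_E\ge\sigma R$.  Choose a point of $N$ with $\rho_E>2$.  By
Lemma~\ref{lem:scale}(a),(b), the origin is joined in $M_{E_j}$ to a point
with $\rho_{E_j}>2$, by a path of bounded length on which $\rho_{E_j}$ is
bounded away from zero.  Stop this path when $\rho_{E_j}$ first equals $2$.
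For large $j$ it contradicts the choice of $E_j$.
\end{proof}

\begin{lemma}[Approximation from inside]\label{lem:approx}
If $E$ is a minimizer in $B_2$, then there are minimizers $E_j$ in $B_1$ such
that $B_1\cap\overline{E_j}\subset E$ and $E_j\to E$ in $B_1$.
\end{lemma}

\begin{proof}
Choose $r\in(1,3/2)$ with $\HH^n(M_E\cap\partial B_r)=0$.  Let
$D_j\Subset E\cap B_2$ be smooth open sets increasing to $E\cap B_2$.
Minimize $P_\Phi(\,\cdot\,;\overline{B_r})$ among the sets which agree with
$D_j$ outside $B_r$, and let $E_j$ be a solution of least volume.

There is $\delta_j\in(0,1/4)$ such that $D_j\subset E+z$ whenever
$|z|<\delta_j$.  For such $z$, with all perimeters taken in $B_{3/2}$,
\[
 P_\Phi(E_j\cap(E+z))+P_\Phi(E_j\cup(E+z))\le P_\Phi(E_j)+P_\Phi(E+z).
\]
The union is a competitor for the minimizer $E+z$.  Hence the intersection
solves the same problem as $E_j$, and $E_j\subset E+z$ by the choice of
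$E_j$.  Thus $E$ contains the $\delta_j$-neighborhood of $E_j\cap B_r$.

Changing the exterior datum from $D_j$ to $E$ changes the energy of any set in
$\overline{B_r}$ by at most $C\HH^n(\partial B_r\cap E\setminus D_j)$, which
tends to zero.  Along a subsequence, the sets
$(E_j\cap B_r)\cup(E\setminus B_r)$ therefore converge to a set
$E_*\subset E$ with $P_\Phi(E_*;B_{3/2})\le P_\Phi(E;B_{3/2})$.  Since
$E_*=E$ outside $B_r$, the set $E_*$ is a minimizer in $B_2$.

By Lemma~\ref{lem:components}, every component of $\Reg E$ or $\Reg E_*$
meets $B_2\setminus\overline{B_r}$, where the two boundaries coincide.  By
Lemma~\ref{lem:contact}(b), the two regular sets are equal and have the same
orientation.  So $D\chi_E=D\chi_{E_*}$, and $E_*=E$ in $B_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
\emph{Step 1: a positive gap.}
Let $(E,F)$ be a nested pair in $U=B_1$, with $0\in M_E$ and $d_F>0$ on
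$M_E$.  We find $x\in M_E\cap B_{1/2}$ with $\rho_E(x)\ge c$ and
$d_F(x)\le Cd_F(0)$.

By Lemma~\ref{lem:harnack}, there is $\gamma=\gamma(n,\Phi)\ge1$ such that
$d_F(x')\le2^\gamma d_F(x)$ whenever $x,x'$ are as in
Lemma~\ref{lem:doubling}.  Thus
\begin{equation}\label{eq:monotone}
 \rho_E(x')^{-\gamma}d_F(x')\le\rho_E(x)^{-\gamma}d_F(x).
\end{equation}
Let $x_1$ maximize $(\frac14-|x|)^\gamma/d_F(x)$ on
$M_E\cap\overline{B_{1/4}}$.  Put $s:=\frac14-|x_1|>0$ and
$\kappa:=1-2^{-1/\gamma}$.  Maximality gives
\[
 d_F(x_1)\le(4s)^\gamma d_F(0),\qquad
 d_F\ge\tfrac12d_F(x_1)\quad\text{on }M_E\cap B_{\kappa s}(x_1).
\]
By Lemmas~\ref{lem:abp} and \ref{lem:scale}(c), some
$x_2\in M_E\cap B_{\kappa s/2}(x_1)\subset B_{1/4}$ satisfies
$\rho_E(x_2)\ge cs$ and $d_F(x_2)\le2d_F(x_1)$.  Consequently,
\begin{equation}\label{eq:start}
 \rho_E(x_2)^{-\gamma}d_F(x_2)\le Cd_F(0).
\end{equation}
Starting at $x_2$, apply Lemma~\ref{lem:doubling} as long as
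$\rho_E<1/(16\Lambda)$.  The scale doubles at each step, so the total
displacement is less than $1/8$, and all the required balls lie in $B_1$.
The process stops at some $x\in B_{1/2}$ with
$1/(16\Lambda)\le\rho_E(x)\le1$.  By \eqref{eq:monotone} and
\eqref{eq:start}, $d_F(x)\le Cd_F(0)$.

\emph{Step 2: the general case.}
Take $x_0=0$ and $r=1$.  Let $E_j$ be given by Lemma~\ref{lem:approx}, and
choose $y_j\in M_{E_j}$ with $y_j\to0$.  Since $M_{E_j}\subset F$, Step~1
applies to $(E_j,F)$ in $B_{1/2}(y_j)$ after rescaling.  It gives
$x_j\in M_{E_j}\cap B_{1/4}(y_j)$ with $\rho_{E_j}(x_j)\ge c$ and
$d_F(x_j)\le Cd_F(y_j)$.  By Lemma~\ref{lem:scale}(a), any limit point of
$(x_j)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smp}(a)]
We have $d_F(x_0)=0$.  Letting $r\to0$ in Proposition~\ref{prop:main}, we
obtain points of $\Reg E\cap M_F$ converging to $x_0$.  By
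Lemma~\ref{lem:components}, applied in a ball about $x_0$, infinitely many of
them lie in one component of $\Reg E$.  By Lemma~\ref{lem:contact}(b), it is
also a component of $\Reg F$.
\end{proof}

\section{Connectedness and the Poincar\'e inequality for even integrands}
\label{sec:even}

In this section, we assume that $\Phi$ is even, so that the exterior
$\R^{n+1}\setminus\overline E$ of a global minimizer is again a minimizer.
This allows us to orient two components so that they bound nested sets.  We
then use the simultaneous blow-down of \cite[Section~6]{Yan26a}, with the
strict maximum principle in place of contact with a plane.

\begin{lemma}[Nesting]\label{lem:nesting}
Let $E_1,E_2$ be nontrivial global minimizers.  Suppose that
$N_i\subset M_{E_i}$ are connected sets of full $\HH^n$-measure with
$N_1\cap M_{E_2}=N_2\cap M_{E_1}=\varnothing$.  After replacing one or both
sets by their exteriors if necessary, we have $E_1\subset E_2$.
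\end{lemma}

\begin{proof}
By connectedness, we can arrange that $N_1\subset E_2$ and
$N_2\cap\overline{E_1}=\varnothing$.  The boundary of $E_1\setminus E_2$ then
lies in the $\HH^n$-null set
$(M_{E_1}\setminus N_1)\cup(M_{E_2}\setminus N_2)$.  Hence
$\chi_{E_1\setminus E_2}$ is constant almost everywhere.  The constant is
zero because $E_1$ is nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}(a)]
Suppose that $N_1\ne N_2$ are components of $\Reg E$.  Each misses the
closure of the other.  Lemmas~\ref{lem:components} and \ref{lem:nesting}
give nontrivial global minimizers $E_1\subset E_2$ with
$|D\chi_{E_1}|+|D\chi_{E_2}|\le|D\chi_E|$.  Blow down the three sets along a
common sequence.  By Proposition~\ref{prop:known}(a),(b), the limits satisfy
\[
 E_1'\subset E_2',\qquad 0\in M_{E_1'}\cap M_{E_2'},\qquad
 \HH^n\llcorner M_{E_1'}+\HH^n\llcorner M_{E_2'}\le\HH^n\llcorner M_{E'}.
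\]
The last inequality forces $\HH^n(M_{E_1'}\cap M_{E_2'})=0$, contrary to
Theorem~\ref{thm:smp}(a).
\end{proof}

As in \cite{BG72}, the passage from connectedness to \eqref{eq:poincare} uses
compactness and the isoperimetric inequality.  The latter enters through the
following lemma.

\begin{lemma}[Functions with small support]\label{lem:small}
There is $\eta=\eta(n,\Phi)>0$ with the following property.  If $E$ is a
minimizer in $B_3$, and $g\ge0$ is Lipschitz with
$\HH^n(M_E\cap B_2\cap\{g>0\})\le\eta$, then
\[
 \|g\|_{L^{n/(n-1)}(M_E\cap B_1)}\le C\int_{M_E\cap B_2}|\nabla g|\,d\HH^n.
\]
\end{lemma}

\begin{proof}
For $t>0$ put $T_t:=T_E\llcorner\{g>t\}$, $b(t):=\|\partial T_t\|(B_2)$, and
$V_t(s):=\|T_t\|(B_s)$.  By slicing \cite[Section~28]{Sim83},
$\int_0^\infty b\,dt\le\int_{M_E\cap B_2}|\nabla g|$.  For almost every $t$
and almost every $s<2$, the boundary of $T_t\llcorner B_s$ has mass at most
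$b(t)+V_t'(s)$.  By the isoperimetric inequality \cite[Section~30]{Sim83} and
projection onto $\overline{B_s}$, it bounds an integral current in
$\overline{B_s}$ of mass at most $C(b(t)+V_t'(s))^{n/(n-1)}$.
Proposition~\ref{prop:known}(d) now gives
\[
 V_t(s)^{1-1/n}\le C_0\bigl(b(t)+V_t'(s)\bigr).
\]
Set $\eta:=(2nC_0)^{-n}$.  If $V_t(1)^{1-1/n}>2C_0b(t)$, then
$(V_t^{1/n})'\ge(2nC_0)^{-1}$ almost everywhere in $(1,2)$.  This gives
$V_t(2)>\eta$, which is excluded.  By Minkowski's inequality,
\[
 \|g\|_{L^{n/(n-1)}(M_E\cap B_1)}\le\int_0^\infty V_t(1)^{1-1/n}\,dt
 \le2C_0\int_0^\infty b(t)\,dt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:poincare}(b) and \ref{thm:smp}(b)]
Take $x_0=0$ and $r=1$, and decrease $\eta$ so that it is smaller than the
constant in \eqref{eq:component-density}.  By Lemma~\ref{lem:scale}(c), there
is $\sigma>0$ such that, for every minimizer in $U\supset B_4$, the set
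$\Theta:=\{\rho_E\ge\sigma\}\cap B_2$ satisfies
\begin{equation}\label{eq:thick}
 \HH^n(M_E\cap B_2\setminus\Theta)\le\eta/2.
\end{equation}
We claim that there is $L\ge4$ such that, for every minimizer in $B_{2L}$,
any two points of $\Theta$ are joined in $\{\rho_E\ge1/L\}$ by a path of
length at most $L$.  Otherwise take counterexamples with $L=j\to\infty$.
Along a subsequence they converge to a global minimizer, and the two points
converge to regular points.  Theorem~\ref{thm:poincare}(a) and
Lemma~\ref{lem:scale}(b) give a contradiction.

Let $I$ be the integral on the right of \eqref{eq:poincare}, put
$\ell:=1/(100L)$, and let $f_x$ be the mean of $f$ over $M_E\cap B_\ell(x)$.
If $\rho_E(x)\ge1/L$, the Euclidean Poincar\'e inequality in graph
coordinates gives $\int_{M_E\cap B_{2\ell}(x)}|f-f_x|\le CI$.  In particular,
$|f_x-f_{x'}|\le CI$ if $x'\in M_E$ and $|x-x'|\le\ell$.  Following the paths
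in the claim, we get $|f_x-f_{x'}|\le CI$ for all $x,x'\in\Theta$.  A bounded
number of balls $B_\ell(x)$ with $x\in\Theta$ cover $\Theta$, so
\[
 \int_\Theta|f-a|\,d\HH^n\le C_1I\qquad\text{for some }a\in\R.
\]
By Chebyshev's inequality and \eqref{eq:thick}, Lemma~\ref{lem:small} applies
to $g:=(|f-a|-2C_1I/\eta)_+$.  This proves \eqref{eq:poincare}.

For Theorem~\ref{thm:smp}(b), dilate and restrict so that $U=B_{2L}$.  By
\eqref{eq:component-density} and \eqref{eq:thick}, every component of
$\Reg E$ which meets $B_1$ also meets $\Theta$.  By the claim, there is only
one such component.  The same holds for $F$, and the two components coincide
by Theorem~\ref{thm:smp}(a).  Hence $D\chi_E=D\chi_F$ in $B_1$, and $E=F$
there.
\end{proof}

The Liouville theorem of \cite{BG72} now carries over.  Weak solutions below
are taken in the local $W^{1,2}$ closure of the Lipschitz functions on $M_E$.

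\begin{corollary}[Liouville theorem]
Let $\Phi$ be even, and let $E$ be a nontrivial global minimizer.  Let $A$ be
a bounded, measurable, uniformly elliptic field of endomorphisms of the
tangent spaces of $M_E$.  Every nonnegative weak solution of
$\dv(A\nabla u)=0$ on $M_E$ is constant.
\end{corollary}

\begin{proof}
We follow \cite{Mos61}, with constants depending also on the ellipticity of
$A$.  Let $v:=u-\inf u+\eps$ with $\eps>0$.  Testing with $\zeta^2/v$, for a
cutoff $\zeta$, gives $\int_{M_E\cap B_r(x)}|\nabla\log v|^2\le Cr^{n-2}$.
By \eqref{eq:poincare}, $\log v$ has bounded mean oscillation on the Ahlfors
regular space $M_E$.  By the John--Nirenberg inequality, there is $p>0$ such
that the product of the means of $v^p$ and $v^{-p}$ over any ball of $M_E$ is
at most $C$.  Letting $r\to\infty$ in \eqref{eq:poincare} gives the Sobolev
inequality for compactly supported functions.  Moser iteration therefore
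bounds $\sup_{B_r(x)}v^{\pm p}$ by $C$ times the mean of $v^{\pm p}$ over
$B_{2r}(x)$.  Thus $\sup v\le C\inf v=C\eps$, and we let $\eps\to0$.
\end{proof}

\section{Proof of the strong halfspace theorem}\label{sec:halfspace}

In this section, we show that the gap between two nonflat nested minimizers
shrinks by a definite factor from one large scale to the next.  The integrand
need not be even.  If the gap did not shrink, one translation would almost
close it along a whole component of a blow-down, and that component would be
flat.  For a global nested pair with $0\in M_E$, define the nonincreasing
function
\[
 \delta(R):=\min\{d_F(x):x\in M_E\cap\overline{B_R}\}.
\]

\begin{lemma}[Decay of the gap]\label{lem:decay}
There is $\eps=\eps(n,\Phi)\in(0,1/2)$ such that, if $\rho_E(0)\le\eps R$ and
$\delta(R)\le\eps R$, then $\delta(R/\eps)\le(1-\eps)\delta(R)$.
\end{lemma}

\begin{proof}
Suppose that $(E_j,F_j)$ are counterexamples with $R=1$ and $\eps_j\to0$.
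Write $\delta_j\in(0,\eps_j]$ for the corresponding value of $\delta(1)$, and
put $t_j:=(1-\eps_j)\delta_j$.  Then
\begin{equation}\label{eq:gap-lower}
 d_{F_j}>t_j\qquad\text{on }M_{E_j}\cap B_{1/\eps_j}.
\end{equation}
Choose $x_j\in M_{E_j}\cap\overline{B_1}$ and $e_j\in\mathbb S^n$ with
$x_j+\delta_je_j\notin F_j$, and set $F_j':=F_j-t_je_j$.  A segment from
$E_j$ to the complement of $F_j$ must meet $M_{E_j}$.  So
\eqref{eq:gap-lower} shows that $(E_j,F_j')$ is a nested pair in
$B_{1/\eps_j-1}$.  Moreover, $d_{F_j'}(x_j)\le\eps_j\delta_j$.
Proposition~\ref{prop:main} gives $z_j\in M_{E_j}\cap B_2$ with
\[
 \rho_{E_j}(z_j)\ge c,\qquad d_{F_j'}(z_j)\le C\eps_j\delta_j.
\]
Along a subsequence, $E_j\to E$, $e_j\to e$, and $z_j\to z\in\Reg E$.  Since
$\rho_{E_j}(0)\to0$, the origin is a singular point of $E$.  Let $N$ be the
component of $\Reg E$ through $z$.

Fix $w\in N$ and points $M_{E_j}\ni w_j\to w$.  Lemmas~\ref{lem:scale}(b) and
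\ref{lem:harnack} give $d_{F_j'}(w_j)=O(\eps_j\delta_j)$.  Hence there are
points $y_j\notin F_j$ with $y_j=w_j+\delta_je+o(\delta_j)$.  By
\eqref{eq:gap-lower} and the $C^2$ convergence near $w$,
\[
 (1-\eps_j)\delta_j\le\dist(y_j,M_{E_j})
 \le\delta_j|e\cdot\nu_E(w)|+o(\delta_j).
\]
Thus $\nu_E=\pm e$ on $N$, and $N$ lies in a hyperplane $\Pi$.

Theorem~\ref{thm:yang}, applied to the minimizer $E_N$ of
Lemma~\ref{lem:components}, shows that $\overline N=\Pi$.  Any other
component $N'$ misses $\Pi$, and so lies on one side of it.  The same
theorem, applied to $E_{N'}$, shows that $\overline{N'}$ is a hyperplane
parallel to $\Pi$.  Therefore $M_E$ is a locally finite union of parallel
hyperplanes.  This contradicts $0\in\Sing E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halfspace}]
Suppose first that $E\subset F$, and translate so that $0\in M_E$.  If $E$ is
a halfspace, then $M_F$ lies in its complement and is a parallel hyperplane
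by Theorem~\ref{thm:yang}.  Otherwise $\rho_E(0)<\infty$, and
Lemma~\ref{lem:decay} applies for all
$R\ge\eps^{-1}\max\{1,\rho_E(0),d_F(0)\}$.  Define $\alpha$ by
$\eps^\alpha=1-\eps$.  Iteration and the monotonicity of $\delta$ give
$\delta(R)=O(R^{-\alpha})$.  Since $d_F=\dist(\,\cdot\,,M_F)$ on $M_E$, this
proves \eqref{eq:decay}.

Now let $\Phi$ be even and let $E,F$ be arbitrary.  If the boundaries meet,
then \eqref{eq:decay} is trivial.  If they are disjoint,
Theorem~\ref{thm:poincare}(a) and Lemma~\ref{lem:nesting} reduce the
statement to the nested case without changing either boundary.
\end{proof}

\section{Disjoint minimizers for non-even integrands}\label{sec:examples}

In this section, we prove Theorem~\ref{thm:examples}.  The operation
$K\mapsto\R^{n+1}\setminus(-\overline K)$ preserves outer normals, and hence
minimality, for every integrand.  We construct two minimizing cones which
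cross each other, but which become disjoint when this operation is applied to
one of them.  The mechanism resembles the nonuniqueness of self-similar
curves for non-even planar anisotropies \cite{Yag06}.  Minimality is proved
with vanishing calibrations, an idea of Lawlor \cite{Law91}.

Let $m\ge2$ and $\R^{n+1}=\R^2\times\R^m$.  For a point $(x,y)$ with $y\ne0$,
put
\[
 z:=x/|y|,\qquad\hat y:=y/|y|,\qquad Z:=(z,\hat y).
\]
Write $e=(\cos\theta,\sin\theta)$ and $e^\perp=\partial_\theta e$.  We use
smooth integrands of the form
\[
 \Phi(\xi,\eta)=|\xi|f(\theta,p),\qquad\xi=|\xi|e,\quad p=|\eta|/|\xi|,
\]
and we call $f$ the profile of $\Phi$.

Let $h(\theta)>0$ be smooth with $h+h''>0$.  It is the support function of an
open convex set $\Omega_h\subset\R^2$.  We use the coordinates $(\theta,s)$
given by
\[
 z=(h+s)e+h'e^\perp,
\]
in which $s$ is the signed distance to $\partial\Omega_h$.  The cone
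$K_h:=\{y\ne0,\ z\in\Omega_h\}$ has boundary $\{s=0\}\cup\{0\}$, and its
outer normal has direction $(e,-h\hat y)$.  Put $g:=f(\theta,h(\theta))$ and
$k:=f_p(\theta,h(\theta))$.  The stationarity equation of $K_h$ will appear
in the form
\begin{equation}\label{eq:ode}
 g+g''=mk(h+h'').
\end{equation}

\begin{lemma}[Divergence-free fields]\label{lem:field}
Assume \eqref{eq:ode}.  Let $b(s)$ be smooth, with $b(0)=1$ and $b'(0)=0$,
and compactly supported in an interval on which $(\theta,s)$ are coordinates.
Define
\begin{equation}\label{eq:field}
 \begin{gathered}
 X_0:=D\Phi(e,-h\hat y),\qquad
 \sigma:=(g+ks)b'-\frac{(m-1)ks}{h+h''+s}\,b,\\
 X:=bX_0-\frac{\sigma}{m+1}Z,
 \end{gathered}
\end{equation}
and extend $X$ by zero.  Then $X$ is bounded, smooth away from the origin,
and divergence free.  Moreover, $X=D\Phi(\nu_{K_h})$ on
$\partial K_h\setminus\{0\}$.
\end{lemma}

\begin{proof}
Differentiating $\Phi$ gives
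\[
 X_0=\bigl((g-hk)e+(g'-h'k)e^\perp,-k\hat y\bigr)
 =\bigl((g+ks)e+g'e^\perp,0\bigr)-kZ.
\]
Functions of $z$ are constant in the direction $Z$, and $|y|\dv Z=m+1$.
Hence, by \eqref{eq:ode},
\[
 |y|\dv X_0=k+\frac{g+ks+g''}{h+h''+s}-(m+1)k=-\frac{(m-1)ks}{h+h''+s}.
\]
It follows that $|y|\dv(bX_0)=\sigma$, and so $\dv X=0$ away from the origin.
The origin is removable because $X$ is bounded.  Finally, $\sigma=0$ when
$s=0$.
\end{proof}

By the divergence theorem, $K_h$ is therefore a global minimizer provided
that
\begin{equation}\label{eq:calibration}
 \Phi^\circ(X)\le1,\qquad\text{where }
 \Phi^\circ(X):=\sup_{\omega\ne0}\frac{X\cdot\omega}{\Phi(\omega)}.
\end{equation}
We next modify a symmetric integrand so that \eqref{eq:ode} has two suitable
solutions.  One of our starting integrands will be the ellipsoidal norm
\[
 |(\xi,\eta)|_m:=\Bigl(\frac{(m-1)|\xi|^2+|\eta|^2}{m}\Bigr)^{1/2}.
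\]

\begin{lemma}[Two stationary cones]\label{lem:two-cones}
Let $\Psi$ be a smooth admissible integrand whose profile $\psi=\psi(p)$
satisfies $\psi(1)=1$ and $\psi'(1)=1/m$.  There are a smooth function
$w(\theta)$, a number $\eps_0>0$, and smooth admissible integrands
$\Phi_\eps$, depending smoothly on $\eps\in[0,\eps_0]$, such that:
\begin{enumerate}
\item $w(\theta)+w(\theta+\pi)\ge4$;
\item $\Phi_0\ge\Psi$, and $\Phi_\eps-\Psi/4$ is convex and nonnegative;
\item both $h_\pm:=1\pm\eps w$ solve \eqref{eq:ode} for $\Phi_\eps$, with
$g=1+O(\eps)$ and $mk=1+O(\eps)$.
\end{enumerate}
If $\Psi=|\cdot|_m$, then $w$, $\eps_0$, and the constants in \textup{(c)} can
be chosen independently of $m$.
\end{lemma}

\begin{proof}
Let $j\ge3$ be odd, and set
\[
 w:=(1+3\cos j\theta)(5-\cos j\theta),\qquad
 q:=\frac{2j^2(3-2\cos j\theta)}{5-\cos j\theta}-1.
\]
Direct computation gives
\[
 w+w''=-qw,\qquad q\ge\tfrac12j^2-1,\qquad
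 w(\theta)+w(\theta+\pi)=10-6\cos^2j\theta.
\]
Put $\mu:=1-1/m$ and
\[
 f^*(\theta,p):=1+\frac{p-1}{m}+\frac{\mu q}{2m}(p-1)^2.
\]
Choose $j$ so large that $f^*_{pp}>\psi''(1)$.  For $\Psi=|\cdot|_m$ we have
$\psi''(1)=\mu/m$, so $j=3$ works, and all the constants below are then
independent of $m$.

For small $\kappa>0$, choose a logarithmic cutoff $\zeta(p)\in[0,1]$ which
equals one near $p=1$, is supported in $\{|p-1|<\kappa\}$, and satisfies
$|(p-1)\zeta'|+|(p-1)^2\zeta''|\le\kappa$.  Let $\Phi_0$ have the profile
$\psi+v$, where $v:=\zeta(f^*-\psi)$.  The function $f^*-\psi$ vanishes to
second order at $p=1$ and is convex in $p$ nearby.  Hence
\[
 v\ge0,\qquad
 |v|+|v_p|+|v_{\theta\theta}|+|v_{\theta p}|\le C\kappa/m,\qquad
 v_{pp}\ge-C\kappa/m.
\]
At a point with $|\xi|=1$, the Hessian of an integrand with profile $f$
annihilates the radial direction.  On the complementary space
$\R e^\perp\times\R^m$ it is
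\[
 \begin{pmatrix}f-pf_p+f_{\theta\theta}&f_{\theta p}\\
 f_{\theta p}&f_{pp}\end{pmatrix}\oplus\frac{f_p}{p}I_{m-1}.
\]
For $f=\psi$ and $p$ near $1$, this matrix is at least $(c/m)I$.  So, for
small $\kappa$, the function $\Phi_0-\Psi/2$ is convex.

The trigonometric polynomial $(qw)^2$ contains only frequencies divisible by
$j$.  Hence $H+H''=(qw)^2$ has a periodic solution $H$.  Let
$\chi\in C_c^\infty([0,\infty))$ equal one on $[0,1]$, and define
\[
 \Phi_\eps(\xi,\eta):=\Phi_0(\xi,\eta)
 -\eps^2\mu|\xi|\Bigl(H+\frac{qw^2}{2m}\Bigr)
 \chi\Bigl(\frac{|\eta|}{\sqrt m\,|\xi|}\Bigr).
\]
In the variables $(\xi,\eta/\sqrt m)$, the last term is $O(\eps^2)$ in $C^2$
of the unit sphere, while $\Psi$ is uniformly positive and elliptic.  This
proves (b) for small $\eps_0$, and (b) implies admissibility.

Finally, let $h=1+\tau w$ with $\tau=\pm\eps$.  For small $\eps_0$ both
cutoffs equal one near $p=h$.  Then $g=1+\tau w/m-\eps^2\mu H$,
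$mk=1+\mu\tau qw$, and $h+h''=1-\tau qw$.  Both sides of \eqref{eq:ode} equal
$1-\tau qw/m-\eps^2\mu(qw)^2$.
\end{proof}

Write $X_\pm$ for the fields \eqref{eq:field} associated with $\Phi_\eps$ and
$h_\pm$.  We verify \eqref{eq:calibration} in two cases.  In the first, the
two cones are small perturbations of the cone over the Clifford torus
considered by Morgan \cite{Mor91}.

\begin{lemma}[Calibration in $\R^4$]\label{lem:four}
For $m=2$, one can choose $\Psi$, $b$, and $\eps>0$ so that
$\Phi_\eps^\circ(X_\pm)\le1$.
\end{lemma}

\begin{proof}
For $\eps=0$ we have $h=g=1$ and $k=1/2$, so $X$ does not depend on $\Psi$.
Write $X=(Ve,Y\hat y)$ and use the variable $u:=s/(2+s)\in(-1,1)$.  Then
\eqref{eq:field} gives
\[
 V+Y=\frac13\Bigl(\frac{2ub}{1-u^2}-\frac{db}{du}\Bigr),\qquad
 V-Y=b+u(V+Y).
\]
For $b=(1-u^2)^3$ we obtain
\[
 |V+Y|=\tfrac83|u|(1-u^2)^2<\tfrac45,\qquad
 0\le V-Y=(1-u^2)^2\bigl(1+\tfrac53u^2\bigr)\le1-\tfrac13u^2.
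\]
Cut $b$ off within a small distance $\beta$ of $u=\pm1$.  This changes $X$ by
$O(\beta^2)$, and only near these endpoints.  Since
$|V|+|Y|=\max|V\pm Y|$, the function $\Gamma:=|V|+|Y|$ satisfies
\begin{equation}\label{eq:nondegenerate}
 \Gamma\le1-cs^2\quad\text{on }\supp b,\qquad\text{for some }c>0.
\end{equation}
Among functions with $\Gamma=1$ and $\partial_s\Gamma=0$ at $s=0$, property
\eqref{eq:nondegenerate} is stable under perturbations which are uniformly
small, and small in $C^2$ near $s=0$.  These two identities hold for all the
functions $\Gamma=\Phi^\circ(X)$ below.  Indeed, at $s=0$ we have
$X=D\Phi(\nu)$, the vector $D\Phi^\circ(X)$ is parallel to the normal $\nu$,
and $\partial_sX$ is parallel to the tangent vector $Z$.

For even $N$, let $\Psi_N:=((|\xi|^N+|\eta|^N)/2)^{1/N}$ and
$N':=N/(N-1)$.  Then
\[
 \Psi_N^\circ(X)=2\bigl((|V|^{N'}+|Y|^{N'})/2\bigr)^{1/N'}
 \longrightarrow|V|+|Y|\qquad\text{as }N\to\infty,
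\]
uniformly, and smoothly near $s=0$.  Fix $N$ so that $\Psi_N^\circ(X)$
satisfies \eqref{eq:nondegenerate}.  For $t\in(0,1)$, the integrand
$\Psi:=(1-t)\Psi_N+t\Psi_2$ satisfies the hypotheses of
Lemma~\ref{lem:two-cones}.  As $t\to0$, we have
$\Psi^\circ(X)\to\Psi_N^\circ(X)$ uniformly.  The convergence is smooth near
$s=0$, because $\Psi_N$ is elliptic where $|\xi|=|\eta|$.  Fix $t$ so that
$\Psi^\circ(X)$ satisfies \eqref{eq:nondegenerate}.  Since $\Phi_0\ge\Psi$,
so does $\Phi_0^\circ(X)$.  For small $\eps>0$ the coordinates $(\theta,s)$
remain valid on $\supp b$, and stability gives \eqref{eq:nondegenerate} for
$\Phi_\eps^\circ(X_\pm)$.
\end{proof}

\begin{lemma}[Narrow calibrations in high dimensions]\label{lem:high}
Let $\Psi=|\cdot|_m$.  Fix a small $\eps>0$ and a function $b$ as in
Lemma~\ref{lem:field}, both independent of $m$, with
$\supp b\subset(-\eps,\eps)$ and $0\le b\le1-s^2$ there.  Then
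$\Phi_\eps^\circ(X_\pm)\le1$ for all sufficiently large $m$.
\end{lemma}

\begin{proof}
All constants here are independent of $m$.  By Lemma~\ref{lem:two-cones}(c),
$|\sigma|\le C|s|$.  Let $\omega_0$ be the positive multiple of
$(e,-h\hat y)$ with $|\omega_0|_m=1$.  Take $\omega$ with $|\omega|_m=1$, and
put $t:=|\omega-\omega_0|_m\le2$.  Lemma~\ref{lem:two-cones}(b) gives
\[
 \Phi_\eps(\omega)\ge\tfrac14,\qquad
 \Phi_\eps(\omega)-X_0\cdot\omega\ge\tfrac18t^2.
\]
We have $Z\cdot(e,-h\hat y)=s$, and the norm of $Z$ dual to $|\cdot|_m$ is at
most $C\sqrt m$.  Hence $|Z\cdot\omega|\le C(|s|+\sqrt m\,t)$.  For
$|s|<\eps$ we conclude that
\begin{align*}
 \Phi_\eps(\omega)-X\cdot\omega
 &\ge\frac{1-b}{4}+\frac{bt^2}{8}-\frac{C|s|}{m}\bigl(|s|+\sqrt m\,t\bigr)\\
 &\ge\frac{s^2}{8}+\frac{t^2}{32}-\frac{Cs^2}{m}-\frac{C|s|t}{\sqrt m}.
\end{align*}
The last expression is nonnegative for large $m$.
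\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $\Phi=\Phi_\eps$ be given by Lemma~\ref{lem:four} or
Lemma~\ref{lem:high}, and put
\[
 K:=K_{h_-},\qquad F:=\R^{n+1}\setminus\bigl(-\overline{K_{h_+}}\bigr).
\]
These cones are calibrated by $X_-(x,y)$ and $X_+(-x,-y)$, respectively, so
they are global minimizers.  By Lemma~\ref{lem:two-cones}(a),
$h_+(\theta+\pi)\ge h_-(\theta)+4\eps$.  Thus $-\Omega_{h_+}$ contains the
$4\eps$-neighborhood of $\Omega_{h_-}$, and
$\overline K\cap\overline F=\{0\}$.

We move $K$ off the vertex by the rescaling argument of Hardt--Simon
\cite{HS85}.  Let $K_j$ approximate $K$ as in Lemma~\ref{lem:approx}.  Then
$r_j:=\dist(0,K_j)$ is positive and tends to zero.  A subsequence of
$r_j^{-1}K_j$ converges to a global minimizer $E\subset K\setminus B_1$ whose
boundary meets $\partial B_1$.  Since $\overline K$ and $\overline F$ are
cones meeting only at the origin, $\dist(E,F)>0$.  Each of $K$ and $F$ misses
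a conical neighborhood of a nonzero linear subspace, so neither contains a
halfspace.  Taking $m=2$ proves (a) for $n=3$.

For $n>3$, write $\{\Phi\le1\}=\{A\le1\}$, where $A$ is a smooth function on
$\R^4$ with $D^2A>0$.  One obtains $A$ by smoothing $\Phi^2$ near the origin.
The gauge $\widetilde\Phi$ of
$\{(\omega,\omega')\in\R^4\times\R^{n-3}:A(\omega)+|\omega'|^2\le1\}$ is
smooth and admissible, and
$\widetilde\Phi(\omega,\omega')\ge\Phi(\omega)=\widetilde\Phi(\omega,0)$.
Slicing a competitor shows that $E\times\R^{n-3}$ and $F\times\R^{n-3}$ are
$\widetilde\Phi$-minimizers.  This completes (a).

For (b), use Lemma~\ref{lem:high} with $m=n-1$.  The supports of the two
calibrations then meet only at the origin, so their sum calibrates $K\cup F$.
The nested minimizing cones $K\subset K\cup F$ differ in every neighborhood
of the origin.

It remains to show that $E\cup F$ is a minimizer.  Let
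$G\triangle(E\cup F)\Subset W$, and take all perimeters in $W$.  The set
$G\cup K\cup F$ is a competitor for $K\cup F$.  The inequality for unions and
intersections therefore gives
\[
 P_\Phi(G)\ge P_\Phi\bigl(G\cap(K\cup F)\bigr)
 =P_\Phi(G\cap K)+P_\Phi(G\cap F).
\]
The sets $G\cap K$ and $G\cap F$ are competitors for $E$ and $F$,
respectively.  Hence $P_\Phi(G)\ge P_\Phi(E)+P_\Phi(F)=P_\Phi(E\cup F)$.
\end{proof}

\end{document}
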